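\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\epsilon}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pdd}{\operatorname{pdd}}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Popular Differences for Corners in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a large abelian group and let $A\subset G^k$ have density $\alpha$. How many corners $x,x+de_1,\dots,x+de_k$ can we find in $A$ with a single difference $d\neq0$? For $k=2$ the guaranteed density is polynomial in $\alpha$. For $k\ge3$ it is known not to be, and the available lower bounds came from hypergraph regularity.

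We show that this problem is governed by the ordinary corners theorem in one dimension less. In cyclic groups of prime order, the guaranteed density is at most the minimum density $c_{k-1}(\alpha)$ of all $(k-1)$-dimensional corners, and at least a bounded iterate of the convex envelope of $c_{k-1}$. It follows that every four-point pattern of full affine dimension has a popular difference of density $\exp(-O(\log^C(2/\alpha)))$. For three-dimensional corners and non-convex planar patterns, this is best possible apart from the value of $C$. We obtain a recurrence theorem of the same strength for three commuting transformations.
\end{abstract}

\section{Introduction}

In 1978, Furstenberg and Katznelson \cite{FK} proved the following extension of Szemer\'edi's theorem. We write $[N]=\{1,\dots,N\}$.

\begin{theorem}
Let $P\subset\Z^r$ be finite and let $\alpha>0$. If $N$ is large enough, then every $A\subset[N]^r$ with $|A|\ge\alpha N^r$ contains a set $x+dP$ with $d\ne0$.
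\end{theorem}

One can ask for many copies with the same $d$. Following \cite{SSZ}, let $\pdd_P(\alpha)$ be the largest number such that every such $A$ contains $(\pdd_P(\alpha)-o(1))N^r$ translates of $dP$ for some $d\neq0$. For progressions of length $3$ and $4$, Green \cite{Green} and Green and Tao \cite{GT} showed that $\pdd_P(\alpha)=\alpha^{|P|}$, as conjectured by Bergelson, Host and Kra \cite{BHK}.

Mandache \cite{Man}, following ergodic work of Chu \cite{Chu}, took up the two-dimensional corner. He showed that the random bound $\alpha^3$ fails, but that $\alpha^4$ holds in $\mathbb{F}_2^n$. Berger \cite{Berger} extended the lower bound to other groups and to $[N]^2$. Fox, Sah, Sawhney, Stoner and Zhao \cite{FSSSZ} showed that the exponent $4$ is sharp. They also showed that for three-dimensional corners $\pdd_P(\alpha)\le\alpha^{c\log(1/\alpha)}$; an ergodic counterexample had been given by Donoso and Sun \cite{DS}. Sah, Sawhney and Zhao \cite{SSZ} proved the same upper bound for any four points of $\Z^2$ that are not in strictly convex position.

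These results leave open how small the answer really is. As noted in \cite{SSZ}, for patterns with at least four points and affine dimension at least two, the known lower bounds came from averaging over all $d$ and using the hypergraph removal lemma (see \cite{Gowers}). Such bounds are of tower type at best. We show that, in every dimension, the freedom to choose $d$ is worth one dimension.

We consider two families of groups: all finite abelian groups, and the cyclic groups of prime order. For $A\subset G^k$ and $d\in G$, let
\[ S_d=\{x\in G^k : x,\ x+de_1,\ \dots,\ x+de_k\in A\}. \]
For a given family, let $M_k(\alpha)$ be the largest $M$ with the following property. For each $\e>0$, each sufficiently large $G$ in the family and each $A\subset G^k$ of density at least $\alpha$, some $d\ne0$ has $|S_d|>(M-\e)|G|^k$. We compare this with the minimum density of all corners,
\[ c_m(\alpha)=\liminf_{|G|\to\infty}\ \min_{A\subset G^m,\ |A|\ge\alpha|G|^m}\ \E_{d\in G}\frac{|S_d|}{|G|^m}. \]
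Let $\bar c_m$ be the largest continuous convex function on $[0,1]$ lying below $c_m$, and let $\bar c_m^{(R)}$ be its $R$-fold iterate. Both $c_m$ and $\bar c_m$ are non-decreasing. Taking products with $G$ shows that $c_m\le c_{m-1}$, and $c_1(\alpha)=\alpha^2$. The line $t\mapsto(t-\alpha/2)c_m(\alpha/2)$ lies below $c_m$, so
\begin{equation}\label{envelope}
\bar c_m(\alpha)\ge\tfrac{\alpha}{2}\,c_m(\alpha/2).
\end{equation}

Our main results are as follows.

\begin{theorem}\label{main}
Let $k\ge2$ and $R=(k+1)2^k$. For either family,
\[ M_k(\alpha)\ge\bar c_{k-1}^{(R)}(\alpha). \]
For the cyclic groups of prime order, we also have $M_k(\alpha)\le c_{k-1}(\alpha)$.
\end{theorem}

The upper bound is an observation from \cite{SSZ}; the lower bound is new. For $k=2$ it recovers Mandache's polynomial bound, with a worse exponent. For $k=3$ we can insert the quasipolynomial corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}.

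\begin{theorem}\label{four}
There is an absolute constant $C$ such that, for every four-point set $P\subset\Z^r$ of affine dimension $r$ and every $0<\alpha\le1$,
\[ \pdd_P(\alpha)\ge\exp\big(-C_P\log^C(2/\alpha)\big), \]
where $C_P$ depends only on $P$.
\end{theorem}

Thus $\pdd_P(\alpha)=\exp(-(\log\frac1\alpha)^{\Theta(1)})$ as $\alpha\to0$, both for three-dimensional corners and for all non-convex four-point patterns spanning the plane. (The case $r=1$ is not our concern here; see \cite{OAI} for recent bounds on progressions.) Both theorems come from the following recurrence theorem.

\begin{theorem}\label{ergodic}
Let $k\ge2$, and let $T_1,\dots,T_k$ be commuting, jointly ergodic, measure-preserving actions of a countably infinite abelian group $\Gamma$ on a standard probability space $(X,\mu)$. For every measurable $A$ and every $\e>0$, the set of $d\in\Gamma$ with
\[ \mu(A\cap T_1^{-d}A\cap\dots\cap T_k^{-d}A)>\bar c_{k-1}^{(R)}(\mu(A))-\e \]
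is syndetic. Here $c_{k-1}$ refers to the family of all finite abelian groups. If $\Gamma$ is a vector space over $\Q$, it may instead refer to the cyclic groups of prime order.
\end{theorem}

To explain the proof, write $G^k$ as the hyperplane $y_0+\dots+y_k=0$. Regularity attaches a label to each proper subset of the coordinates. For a suitably chosen $d$, the number of corners is computed by treating the labels of pairs, triples and so on as independent. The hypothesis on $A$, on the other hand, concerns the joint law of the labels on the hyperplane. For $k=2$ the two laws agree, which is why Mandache's argument works. For $k=3$ they do not: a label $\phi(y_0)\cdot y_1$ is determined by $y_0$, $\phi(y_0)\cdot y_2$ and $\phi(y_0)\cdot y_3$. We make the labels independent one at a time. The main point is that the dependence is always controlled by a bounded tower of compact abelian groups, and that each group can be removed by one use of the corners theorem in dimension at most $k-1$.

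Section~\ref{construction} proves the upper bound. Section~\ref{factors} sets up the language of factors, and Section~\ref{resampling} carries out the step just described. In Section~\ref{counting} we deduce Theorems~\ref{ergodic} and~\ref{main}, and Section~\ref{bounds} gives the explicit bounds.

Several tools are borrowed. Lemma~\ref{closed} belongs to the theory of sated extensions of Austin \cite{AustinI} and de la Rue \cite{Rue}. The modified actions on relative products follow Host \cite{Host} and Austin. The induction over up-sets follows Tao \cite{Tao} and Austin \cite{AustinRemoval}, and weighting by the Kronecker factor is used as in \cite{Chu}. Abelian structure groups appear in \cite{HK,AustinII}, although we obtain ours by a direct argument.

\section{Construction}\label{construction}

We recall the dilation argument of \cite{SSZ}. Let $G=\Z/p\Z$, and let $A_0\subset G^{k-1}$ have density at least $\alpha$ and corner density $c$. Put
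\[ A=\{(zx,z):x\in A_0,\ z\neq0\}\cup(G^{k-1}\times\{0\}), \]
which has density at least $\alpha$. Fix $d\ne0$. An element of $S_d$ with last coordinate $z\ne0$ gives a corner in $A_0$ with difference $d/z$, and distinct elements give distinct corners. Hence $|S_d|\le(c+1/p)p^k$. This proves $M_k(\alpha)\le c_{k-1}(\alpha)$.

\section{Factors}\label{factors}

A \emph{system} is a measure-preserving action of a fixed countable abelian group on a standard probability space. A \emph{factor} is an invariant $\sigma$-algebra, taken modulo null sets. We treat a factor as a system in its own right, and we treat a system as a factor of each of its extensions. A \emph{coordinate} for a factor is a map to a standard space which generates it. We write $Y\perp Y'\mid B$ for conditional independence. The relatively independent product of countably many systems over a common factor is again a system, and we call it their \emph{relative product}.

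A \emph{rule} $\cF$ assigns a factor $\cF(Z)$ to each system $Z$, in such a way that $\cF(Y)\subset\cF(Z)$ under every factor map $Z\to Y$. It is \emph{closed} if we always have $\cF(Y)=Y\cap\cF(Z)$. For instance, the sets invariant under a given subgroup form a closed rule. Joins of rules are rules, and intersections of closed rules are closed. Let $\cF^*(Y)$ consist of the sets in $Y$ which lie in $\cF(Z)$ for some extension $Z$ of $Y$.

\begin{lemma}\label{closed}
For every rule $\cF$, the rule $\cF^*$ is closed, and each $Y$ has an extension $Z$ with $\cF^*(Y)\subset\cF(Z)$. If $\cF$ is closed and $Y$ is any factor of any system $Z$, then
\[ Y\perp\cF(Z)\mid\cF(Y). \]
\end{lemma}
\begin{proof}
Countably many extensions of $Y$ have a common extension, namely their relative product. So $\cF^*(Y)$ is an invariant $\sigma$-algebra, and by separability one extension suffices. If $Y'$ extends $Y$, then taking relative products with $Y'$ shows that $\cF^*(Y)\subset\cF^*(Y')$. The inclusion $Y\cap\cF^*(Y')\subset\cF^*(Y)$ is immediate.

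Now let $\cF$ be closed and let $f\in L^2(\cF(Z))$. Let $Z'$ be the relative product of copies $z_1,z_2,\dots$ of $Z$ over $Y$. The functions $f(z_i)$ are $\cF(Z')$-measurable, and their averages converge to $\E(f|Y)$. Hence $\E(f|Y)$ is measurable with respect to $Y\cap\cF(Z')=\cF(Y)$, as required.
\end{proof}

\section{Resampling}\label{resampling}

Fix a non-empty finite set $E$ and an integer $m\ge1$. In this section systems are actions of $\Gamma^{E\times[m]}$, that is, commuting $\Gamma$-actions $Q_r$ for $r\in E\times[m]$. The function $c_m$ refers to a family allowed in Theorem~\ref{ergodic}.

Let $\cI_r$ be the rule of $Q_r$-invariant sets. Let $\cW$ be the rule of sets invariant under all $Q_{v,i}^tQ_{v,i'}^{-t}$. Define
\[ \cU_i=\bigvee_{v\in E}\cI_{v,i},\qquad \cN=\bigvee_{v\in E}(\cW\cap\cI_{v,1}),\qquad \cW_j=\cW\cap(\cU_1\vee\dots\vee\cU_j)^*, \]
and put $\cW_{m+1}=\cW$. The rules $\cW_1\subset\dots\subset\cW_{m+1}$ are closed.

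\begin{lemma}\label{magic}
For every $i$ we have $\cW\cap\cU_i^*=\cN^*$. In particular $\cW_1=\cN^*$.
\end{lemma}
\begin{proof}
Since $\cN\subset\cW\cap\cU_i$, one inclusion is clear. For the other, let $f$ be measurable with respect to both $\cW(Z)$ and $\cU_i(Z)$. On the relative product of two copies $z,z'$ of $Z$ over $\cW(Z)$, let the direction $(v,i')$ act by $Q_{v,i'}\times Q_{v,i}$. This preserves the measure, and $z$ is a factor map. The whole of $z'$ is now $\cW$-measurable, so $f(z')$ is $\cN$-measurable. Finally, $f(z)=f(z')$.
\end{proof}

Let $(X,\mu)$ be a system. Let $u_i$ be a coordinate for $\cU_i(X)$, and let $w$ be one for $\cW(X)$. Take $\{0,1\}$-valued measurable functions $F(x)$ and $F_i(u_i,w)$, and put
\[ J_j=\E\,F(x)\prod_{i=1}^mF_i(u_i(x),w'), \]
where $x\sim\mu$ and, given $x$, the point $w'$ is drawn from the conditional law of $w$ on $\cW_j(X)$. By Lemmas~\ref{closed} and~\ref{magic}, $w\perp u_i\mid\cW_1(X)$. So $(u_i,w')$ has the same law as $(u_i,w)$, and $J_j$ is well defined. Note that $J_{m+1}=\E\,F\prod F_i$. The aim of this section is the following.

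\begin{theorem}[Resampling Theorem]\label{resample}
$J_1\ge\bar c_m^{(m)}(J_{m+1})$.
\end{theorem}

The first step needs only Cauchy--Schwarz. Put $H=\prod F_i$ and $U=(\cU_1\vee\dots\vee\cU_m)^*(X)$. Lemma~\ref{closed} gives $w\perp U\mid\cW_m(X)$, so
\[ J_m=\E\big(F\,\E(H|U)\big)\ge\E\big(\E(FH|U)^2\big)\ge J_{m+1}^2\ge\bar c_m(J_{m+1}). \]

It remains to show that $J_{j-1}\ge\bar c_m(J_j)$ for $2\le j\le m$. The conditional law of $w$ on $\cW_j(X)$ is the law of $\omega(w_j,\xi)$, where $\omega$ is measurable, $w_j$ is a coordinate for $\cW_j(X)$, and $\xi$ is uniform on $[0,1]$. By fixing $\xi$ and then using Jensen's inequality, we may assume that each $F_i$ depends only on $u_i$ and $w_j$.

We therefore change notation. Put $W=\cW_j(X)$ and $\cB=\cW_{j-1}$. From now on $w$ is a coordinate for $W$, and $b$ is one for $\cB(X)=\cB(W)$. We write $\mu_b$ for conditional laws given $b$. By another use of Jensen's inequality, it suffices to prove the following.

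\begin{claim}\label{layer}
For almost every $b$,
\[ \iint F(x)\prod_iF_i(u_i(x),w')\df\mu_b(w')\df\mu_b(x)\ge\bar c_m\Big(\int F\prod_iF_i\df\mu_b\Big). \]
\end{claim}

We will use the closed rules
\[ \cU_i^+=(\cU_i\vee\cB)^*,\qquad\cV=(\cU_1\vee\dots\vee\cU_{j-1})^*. \]
By definition $\cW\cap\cV=\cB$. Also $\cW\cap\cU_i^+=\cB$. Indeed, in any system, if $a$ and $\beta$ are bounded and measurable for $\cU_i$ and $\cB$ respectively, then $\E(a\beta|\cW)=\beta\,\E(a|\cW)$, which is $\cB$-measurable by Lemmas~\ref{closed} and~\ref{magic}. Hence, for every factor $Y\subset\cW(Z)$ of any system $Z$,
\begin{equation}\label{star}
Y\perp\cU_i^+(Z)\mid\cB(Y)\qquad\text{and}\qquad Y\perp\cV(Z)\mid\cB(Y).
\end{equation}

\subsection{Group structure}

Let $W^{[2]}$ be the relative product of two copies $w,w'$ of $W$ over $b$, and let $h=h(w,w')$ be a coordinate for $\cB(W^{[2]})$. It determines $b$. By Lemma~\ref{closed}, given $b$, it is independent of $w$ and also of $w'$.

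\begin{lemma}\label{group}
There is a measurable map $\tau$ with $w'=\tau_h(w)$ almost surely. For almost every $b$, the space $(W,\mu_b)$ can be identified with a compact metrizable abelian group $K_b$ with its Haar measure, in such a way that $w'-w$ is a function of $h$.
\end{lemma}

We do not need $K_b$ to depend measurably on $b$, since we only use the group operation after fixing $b$.

\begin{proof}
Choose an extension $Z_0$ of $W$ in which $W\subset\cU_1\vee\dots\vee\cU_j$. Let $u$, $v$ and $c$ be coordinates for $\cU_j^+(Z_0)$, $\cV(Z_0)$ and their intersection. Then $w=\phi(u,v)$ for some $\phi$, and $c$ determines $b$. Lemma~\ref{closed} gives $u\perp v\mid c$, and (\ref{star}) gives $w\perp u\mid b$ and $w\perp v\mid b$.

Let $Z$ be the system formed by copies $u^1,u^2$ of $u$ and $v^1,v^2$ of $v$, all independent given $c$. Put $w_{st}=\phi(u^s,v^t)$. Given $(u^1,v^1)$, the points $w_{12}$ and $w_{21}$ are independent with law $\mu_b$. By symmetry, any three of the four points $w_{st}$ are independent given $b$.

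\underline{Step 1: parallel sides have the same $h$.} The variables $v^1$, $v^2$ and $h(w_{21},w_{22})$ are all $\cV(Z)$-measurable. By Lemma~\ref{closed} we have $u^2\perp\cV(Z)\mid c$. So, given $(v^1,v^2)$, the variable $h(w_{21},w_{22})$ is both a function of $u^2$ and independent of $u^2$. It is therefore a function of $(v^1,v^2)$ alone. The same argument applies to columns, with $\cU_j^+$ in place of $\cV$. We may thus write
\[ h_1=h(w_{11},w_{12})=h(w_{21},w_{22}),\qquad h_2=h(w_{11},w_{21})=h(w_{12},w_{22}). \]

\underline{Step 2: $w'$ is a function of $w$ and $h$.} By (\ref{star}), $(w_{21},w_{22})\perp(v^1,v^2)\mid h_1$. Since $u^1\perp u^2\mid(v^1,v^2)$, it follows that
\begin{equation}\label{row}
(w_{21},w_{22})\perp(u^1,v^1,v^2)\mid h_1.
\end{equation}
Let $\psi$ be a bounded real function on $W$. By (\ref{row}) and its analogue for columns,
\[ \E(\psi(w_{22})|w_{11},w_{12},w_{21})=\E(\psi(w_{22})|w_{21},h_1)=\E(\psi(w_{22})|w_{12},h_2). \]
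This is a function of $(w_{21},w_{22})$, and also of $(w_{12},w_{22})$. As these three points are independent given $b$, it equals $\psi'(w_{22})$ for some $\psi'$. Put $\psi_0=\psi-\psi'$. Then $\E(\psi_0(w_{22})|w_{21},h_1)=0$, and so (\ref{row}) gives
\[ \E(\psi_0(w_{21})\psi_0(w_{22})|v^1,v^2)=0. \]
For almost every $c$, this says that the Hilbert--Schmidt operator $L$ with kernel $\psi_0(\phi(u,v))$ satisfies $L^*L=0$. Hence $\psi_0=0$. As $\psi$ was arbitrary, $w_{22}$ is a function of $(w_{21},h_1)$. This defines $\tau$.

\underline{Step 3: the maps $\tau_h$ commute.} Fix a typical $b$. Almost every $\tau_h$ preserves $\mu_b$, because $w$ and $w'$ are each independent of $h$. The variables $w_{11}$, $h_1$ and $h_2$ are independent, and Step 1 gives
\[ \tau_{h_1}\tau_{h_2}w_{11}=w_{22}=\tau_{h_2}\tau_{h_1}w_{11}. \]

\underline{Step 4: diagonalising.} For bounded $\eta$, consider the operator
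\[ L_\eta\psi(w)=\E_h\,\eta(h)\psi(\tau_hw)=\int\eta(h(w,w'))\psi(w')\df\mu_b(w'). \]
These operators are compact, and they commute by Step 3. They are closed under adjoints, since the automorphism exchanging $w$ and $w'$ preserves $\cB(W^{[2]})$. So they have an orthonormal basis of joint eigenfunctions. For distinct basis elements $\chi,\chi'$ we have $\E_h\,\eta(h)\langle\chi\circ\tau_h,\chi'\rangle=0$ for all $\eta$. It follows that $\chi(w')=\hat\chi(h)\chi(w)$ for some function $\hat\chi$, necessarily of modulus $1$. Then $|\chi(w')|=|\chi(w)|$, so $|\chi|=1$.

Let $\mathcal X$ be the group of all unimodular $\chi$ satisfying such an equation. It spans $L^2(\mu_b)$. Conditioning on $h$ gives $\int\chi=\hat\chi(h)\int\chi$, so each $\chi\in\mathcal X$ is constant or has mean zero. Hence $\mathcal X$ is countable modulo constants. Since the circle is divisible, the constants have a complement $\mathcal X_0$ in $\mathcal X$, and $\mathcal X_0$ is an orthonormal basis. Let $K_b$ be the dual group of $\mathcal X_0$. The map $w\mapsto(\chi(w))_{\chi\in\mathcal X_0}$ is the required identification.
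\end{proof}

\subsection{Connectedness}

The next lemma is needed only for the cyclic groups of prime order.

\begin{lemma}\label{connected}
If $\Gamma$ is a vector space over $\Q$, then almost every $K_b$ is connected.
\end{lemma}
\begin{proof}
It suffices to show that $pK_b=K_b$ almost surely, for each prime $p$. The map $(h,w)\mapsto(h,\tau_hw)$ on $W^{[2]}$ preserves the measure and commutes with the action. So the operator $\psi\mapsto\E(\psi(\tau_h^pw)|w)$ commutes with the action too. On a typical fibre it averages over $pK_b$. Its fixed functions therefore define a factor $Y$ of $W$ whose fibre over $b$ is $K_b/pK_b$. We must show that $Y=\cB(Y)$.

For $D\subset E\times[m]$, put $\cF_D=(\bigvee_{s\in D}\cI_s)^*$. We know that $Y=\cF_D(Y)$ for $D=E\times[j]$, and we want this for $D=E\times[j-1]$. We remove one direction at a time. So suppose that $Y=\cF_D(Y)$, where $D$ contains $E\times[j-1]$ and $r'=(v,j)$. Put $r=(v,1)$ and $\cF=\cF_{D\setminus\{r'\}}$. Note that $\cF$ contains $\cB$ and $\cI_r$. If $Y\ne\cF(Y)$, there is a bounded real $f\ne0$ on $Y$ with $\E(f|\cF(Y))=0$. We derive a contradiction.

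\underline{Step 1: finding an eigenfunction.} In some extension $Z$ of $Y$ there are bounded real $Q_s$-invariant functions $a_s$ with $\int f\prod_{s\in D}a_s\ne0$. For each $s\in D\setminus\{r,r'\}$ in turn, replace $Z$ by the relative product of two copies of $Z$ over $\cI_s$. Let $Q_s$ act on the first copy only, and let all other directions act diagonally. Discard $a_s$ and replace each remaining function by its tensor square. By Cauchy--Schwarz the integral remains non-zero. The first copy is a factor, and the second is $\cI_s$-measurable.

We end with an extension $Z$ of $Y$ and a function $\Phi=fa$, where $a$ is $\cF(Z)$-measurable. The function $\Phi$ is invariant under all $Q_r^tQ_{r'}^{-t}$, and $\int\Phi a_ra_{r'}\ne0$. On the relative product of two copies of $Z$ over $\cI_r$, with the diagonal action, $\Phi\otimes\Phi$ correlates with $a_{r'}\otimes a_{r'}$. By the mean ergodic theorem,
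\[ \E(\Phi\otimes\Phi|\cI_r)=\E(\Phi\otimes\Phi|\cI_{r'})\neq0. \]
Now replace $Z$ by its factor $Y\vee\cF(Z)$, which contains $\Phi$ and $\cI_r(Z)$. Write $(y,\varphi)$ for coordinates of $Y$ and $\cF(Z)$. By the Koopman--von Neumann theorem, $\Phi$ correlates with an eigenfunction on a positive proportion of the ergodic components of $Q_r$. A measurable selection gives a function $g(y,\varphi)$ with
\[ |g|=1,\qquad g\circ Q_r^t=\theta_tg,\qquad\int fag\ne0, \]
where each $\theta_t$ is $Q_r$-invariant. By Lemma~\ref{closed}, we have our contradiction once we show that $g$ is $\cF(Z)$-measurable.

\underline{Step 2: $g^p$ is $\cF(Z)$-measurable.} Form the relative product $(y,y',\varphi)$ over $\varphi$. Extend it by copies $w,w'$ of $W$ lying over $y,y'$, and by a further copy $w''$ independent of everything else given $b$. Call the result $\hat Z$, and condition on $\cF(\hat Z)$.

This fixes $\varphi$, $h(w'',w)$ and $h(w'',w')$, and hence fixes $t=y'-y\in K_b/pK_b$. It also fixes $\zeta=g(y',\varphi)/g(y,\varphi)$, which is $Q_r$-invariant. By Lemma~\ref{closed}, both $y$ and $y'$ still have the conditional law of $y$ given $\varphi$. That law is therefore invariant under translation by $t$, and $g(y+t,\varphi)=\zeta g(y,\varphi)$ almost everywhere for it. Since $pt=0$, we get $\zeta^p=1$. Thus $g(y,\varphi)^p=g(y',\varphi)^p$ almost surely. As $y\perp y'\mid\varphi$, the function $g^p$ depends only on $\varphi$.

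\underline{Step 3: taking the root.} Let $\tilde Z$ be $Z$ with $Q_r^t$ replaced by $Q_r^{t/p}$. Making this change in any system preserves every $\cI_s$, so $\cF(\tilde Z)=\cF(Z)$. On the relative product of $Z$ and $\tilde Z$ over $\cI_r$, the function $g(z)/g(\tilde z)^p$ is $Q_r$-invariant, because $\theta_t=\theta_{t/p}^p$. By Step 2, $g(z)$ is therefore $\cF$-measurable in this extension. Since $\cF$ is closed, $g$ is $\cF(Z)$-measurable.
\end{proof}

\subsection{Finding corners}

\begin{proof}[Proof of Claim~\ref{layer}]
We first build a random $m$-dimensional grid of points of $X$. Put $Z_0=X$. For $i=1,\dots,m$, let $Z_i$ be the relative product over $\cU_i^+(Z_{i-1})$ of copies of $Z_{i-1}$ indexed by $a_i\in\mathbb{N}$. Then $Z_m$ consists of points $x_{\mathbf a}\in X$ for $\mathbf a\in\mathbb{N}^m$. They all have the same $b$, and $u_i(x_{\mathbf a})$ does not depend on $a_i$.

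At stage $i$, let $w^{(a)}$ be the value of $w(x_{1,\dots,1})$ in copy $a$. By (\ref{star}), the $w^{(a)}$ are independent with law $\mu_b$, given $b$. Put $s_{i,a}=w^{(a)}-w^{(1)}\in K_b$. By Lemma~\ref{group}, for $a\ne1$ this is determined by $h(w^{(1)},w^{(a)})$. That variable is $\cB(Z_i)$-measurable, and so it is shared by all copies at later stages. By induction,
\[ w(x_{\mathbf a})=w(x_{1,\dots,1})+s_{1,a_1}+\dots+s_{m,a_m}. \]
Now condition on a typical value of $\cB(Z_m)$. Then $b$ and all the $s_{i,a}$ are constants, and each sequence $(s_{i,a})_a$ is dense in $K=K_b$. By Lemma~\ref{closed}, each $x_{\mathbf a}$ has law $\mu_b$.

For $t\in K$, put
\[ \Theta(t)=\int F(x)\prod_iF_i(u_i(x),w(x)+t)\df\mu_b(x). \]
The left side of the claim is $\int_K\Theta$. Under $\mu_b$, the variable $w$ is Haar distributed and independent of each $u_i$. So, given $\e>0$, there is an open neighbourhood $O$ of $0$ such that
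\begin{equation}\label{cont}
\|F_i(u_i,w+t)-F_i(u_i,w+t')\|_{L^1(\mu_b)}\le\e\quad\text{whenever }t-t'\in O.
\end{equation}

Choose a closed subgroup $K'\subset O$ such that $K/K'$ is the product of a torus and a finite group. There are arbitrarily large groups $L$ in our family with homomorphisms $L\to K/K'$ whose images equidistribute. For the family of all groups, use torsion subgroups, multiplied by large groups mapping to zero. For the groups of prime order, $K/K'$ is a torus by Lemma~\ref{connected}, and we can use a random homomorphism from $\Z/p\Z$ with $p$ large. Lift such a homomorphism to a map $\gamma:L\to K$. If $L$ is large enough, then
\[ \E_{d\in L}\Theta(\gamma(d))\le\int_K\Theta+(m+1)\e. \]
Moreover, every subset of $L^m$ of density $\beta$ then has corner density at least $\bar c_m(\beta)-\e$. This holds uniformly in $\beta$, because $\bar c_m$ is uniformly continuous.

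For each $i$ and each $l\in L$, choose $a_i(l)$ with $s_{i,a_i(l)}$ so close to $\gamma(l)$ that
\[ s_{i,a_i(l+d)}-s_{i,a_i(l)}-\gamma(d)\in O\quad\text{for all }l,d\in L. \]
For $\mathbf l\in L^m$ write $x[\mathbf l]=x_{a_1(l_1),\dots,a_m(l_m)}$. Let $\mathcal A$ be the random set of $\mathbf l$ such that $F\prod F_i$ equals $1$ at $x[\mathbf l]$. Its expected density is $\beta=\int F\prod F_i\df\mu_b$. By Jensen's inequality, its expected corner density is at least $\bar c_m(\beta)-\e$.

On the other hand, $x[\mathbf l+de_i]$ has the same $u_i$ as $x[\mathbf l]$. Its $w$-coordinate is $w(x[\mathbf l])+t_i$, for a constant $t_i\in\gamma(d)+O$. By (\ref{cont}), the corner $\mathbf l,\mathbf l+de_1,\dots,\mathbf l+de_m$ lies in $\mathcal A$ with probability at most $\Theta(\gamma(d))+m\e$. Hence $\bar c_m(\beta)\le\int_K\Theta+(2m+2)\e$, and we let $\e\to0$.
\end{proof}

This proves Claim~\ref{layer}, and with it Theorem~\ref{resample}.

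\section{Counting}\label{counting}

We now prove Theorem~\ref{ergodic}, using the symmetric form of the problem. Put $V=\{0,\dots,k\}$ and $\Delta=\{t\in\Gamma^V:\sum t_i=0\}$. The actions $T_1,\dots,T_k$ are the same thing as one action $T$ of $\Delta$, with $T^{d(e_j-e_0)}=T_j^d$. For $S\subset V$, let $\cI_S$ consist of the sets invariant under every $t\in\Delta$ supported on $S$. Put
\[ \cN_S=\bigvee_{v\notin S}\cI_{S\cup\{v\}}. \]
Call $S$ \emph{small} if $1\le|S|\le k-1$. For small $S$, put $E=V\setminus S$. Every $\Delta$-system becomes a $\Gamma^{E\times S}$-system on setting $Q_{v,i}^t=T^{t(e_v-e_i)}$. In the notation of Section~\ref{resampling} we then have $m=|S|$ and
\[ \cW=\cI_S,\qquad\cU_i=\bigvee_{v\notin S}\cI_{\{i,v\}},\qquad\cN=\cN_S. \]
Closures are always taken among $\Gamma^{E\times S}$-systems.

\subsection{Choosing the differences}

\begin{lemma}\label{sated}
Every ergodic $\Delta$-system has an ergodic extension $X$ with $\cN^*(X)=\cN_S(X)$ for every small $S$.
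\end{lemma}
\begin{proof}
Let $X_0$ be ergodic. For each small $S$, take a $\Gamma^{E\times S}$-extension $Z$ with $\cN^*(X_0)\subset\cN(Z)$. The action on $\cW(Z)$ passes through $\Gamma^E\cong\Delta/\{t:t\text{ supported on }S\}$. So $\cW(Z)$ is a $\Delta$-system extending $\cI_S(X_0)$, and we can form its relative product with $X_0$. Doing this for all $S$ gives a $\Delta$-extension $X_1$ with $\cN^*(X_0)\subset\cN_S(X_1)$ for all small $S$.

These inclusions say that countably many functions are almost everywhere limits of sums of products of invariant functions. They therefore hold in almost every ergodic component of $X_1$. Almost every component is also an extension of $X_0$, so we may take $X_1$ ergodic.

Repeat this, and let $X$ be the inverse limit of $X_0,X_1,\dots$. If $f$ is bounded and $\cN^*(X)$-measurable, then $\E(f|X_n)$ is $\cN^*(X_n)$-measurable by Lemma~\ref{closed}, and hence $\cN_S(X)$-measurable. Let $n\to\infty$.
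\end{proof}

We assume from now on that $X$ is as in Lemma~\ref{sated}. Let $\lambda_d$ be the law of $(x_0,\dots,x_k)=(x,T_1^dx,\dots,T_k^dx)$. The couplings of $k+1$ copies of $\mu$ are sequentially compact, where convergence means convergence of $\int\prod f_j(x_j)$ for all bounded $f_j$. Write $\mathcal A_v=\cI_{V\setminus\{v\}}$.

\begin{lemma}\label{joining}
Let $(\Phi_n)$ be a F{\o}lner sequence in $\Gamma$. There is a limit $\lambda$ of convex combinations of the $\lambda_d$, with $d\in\bigcup\Phi_n$, which has the following properties.
\begin{itemize}
\item[(a)] If $f$ is $\cI_S$-measurable and $i,j\in S$, then $f(x_i)=f(x_j)$ almost surely.
\item[(b)] If $S$ is small and $i\in S$, then the $\cI_S$-coordinate of $x_i$ is independent of $(x_j)_{j\notin S}$, given the $\cN_S$-coordinate of $x_i$.
\item[(c)] If each $F_i$ is bounded and measurable for $\bigvee_{v\ne i}\mathcal A_v$, then $\int\prod F_i(x_i)\df\lambda=\int\prod F_i\df\mu$.
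\end{itemize}
\end{lemma}
\begin{proof}
Property (a) holds for each $\lambda_d$, and passes to limits. After passing to a subsequence, let $\lambda^*=\lim_n\E_{d\in\Phi_n}\lambda_d$. This measure is invariant under the diagonal action of $\Delta$. For each $i$ and $d$, it is also invariant under $(x_j)_j\mapsto(T^{d(e_j-e_i)}x_j)_j$.

Fix a small $S$ and $i\in S$, and let $t\in\Delta$ act on $x_j$ by $T^{t+t_i(e_j-e_i)}$. This makes $\lambda^*$ a system with factor $x_i$. For $j\notin S$, the whole of $x_j$ is $\cI_{\{i,j\}}$-measurable, and so is $\cU_i$-measurable. Apply Lemma~\ref{closed} to the rule $\cU_i^*$ and the factor $\cI_S(X)$. Together with Lemmas~\ref{magic} and~\ref{sated}, this gives (b) for $\lambda^*$.

To obtain (c), we introduce weights. For $v\ge1$, the action $T_v$ is ergodic on $\mathcal A_v$ and trivial on the other factors among $\mathcal A_1,\dots,\mathcal A_k$. So these $k$ factors are independent. By the spectral theorem, the functions on their product which are invariant under all $T_1^dT_v^{-d}$ are spanned by products $g_\chi=g_{1,\chi}\cdots g_{k,\chi}$. Here $g_{v,\chi}$ is a unimodular $T_v$-eigenfunction on $\mathcal A_v$, and $\chi$ runs over the countable group $\Lambda\subset\hat\Gamma$ of common eigenvalues.

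Take bounded $\mathcal A_v$-measurable functions $f_v$, and expand $\E(f_1\cdots f_k|\mathcal A_0)$ in the $g_\chi$. We get
\[ \int f_0(x_1)\prod_{v\ge1}f_v(x_0)\df\lambda_d=\sum_{\chi\in\Lambda}a_\chi\overline{\chi(d)}, \]
where $\sum|a_\chi|<\infty$ and $\sum a_\chi=\int f_0\cdots f_k\df\mu$. Let $(\Psi_q)$ be a F{\o}lner sequence in $\Lambda$, and put
\[ \nu_q=|\Psi_q|^{-1}\Big|\sum_{\chi\in\Psi_q}\chi\Big|^2,\qquad\lambda^{(q)}=\lim_n\E_{d\in\Phi_n}\nu_q(d)\lambda_d. \]
The limit exists and is a multiple $\psi_q\lambda^*$ of $\lambda^*$. Indeed, $\chi(d)=g_\chi(x_1)\overline{g_\chi(x_0)}$ holds $\lambda_d$-almost everywhere, so $\nu_q(d)$ equals a fixed bounded function $\psi_q$ of the $\mathcal A_v$-coordinates. By (a), each of these coordinates can be read from some $x_j$ with $j\notin S$, because $|S|\le k-1$.

Thus $\lambda^{(q)}$ satisfies (b). Explicitly, a bounded $\cI_S$-measurable function of $x_i$ with zero conditional expectation on $\cN_S$ is orthogonal to every product $\prod_{j\notin S}f_j(x_j)$. This property passes to limits.

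Let $\lambda$ be a limit point of the $\lambda^{(q)}$. The coefficients of $\nu_q$ lie in $[0,1]$ and tend to $1$ at each $\chi\in\Lambda$. So $\int f_0(x_1)\prod_{v\ge1}f_v(x_0)\df\lambda=\int f_0\cdots f_k\df\mu$. Property (c) follows from (a), linearity and approximation in $L^2$.
\end{proof}

\subsection{Removing the labels}

Let $\cS$ be a collection of non-empty subsets of $V$ which is closed under taking supersets and contains all sets of size $k$. Put
\[ \cF_i^{\cS}=\bigvee_{S\in\cS,\ S\ni i}\cI_S,\qquad R(\cS)=\sum_{S\in\cS\text{ small}}|S|. \]

\begin{claim}\label{induction}
If each $F_i$ is $\{0,1\}$-valued and $\cF_i^{\cS}$-measurable, then
\[ \int\prod_iF_i(x_i)\df\lambda\ge\bar c_{k-1}^{(R(\cS))}\Big(\int\prod_iF_i\df\mu\Big). \]
\end{claim}
\begin{proof}
If $\cS$ has no small member, this is Lemma~\ref{joining}(c). Otherwise, let $S$ be a member of least size and put $\cS'=\cS\setminus\{S\}$. Let $z_i$, $w$ and $n$ be coordinates for $\cF_i^{\cS'}$, $\cI_S$ and $\cN_S$. For $i\notin S$, the function $F_i$ depends only on $z_i$. For $i\in S$, it has the form $F_i(z_i,w)$.

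Every member of $\cS'$ has an element outside $S$. It follows that $\cN_S\subset\cF_i^{\cS'}\subset\cU_i$ for $i\in S$. It also follows, by (a), that under $\lambda$ each $z_i(x_i)$ is a function of $(x_j)_{j\notin S}$.

Write the conditional law of $w$ given $n$ as the law of $\omega(n,\xi)$, with $\xi$ uniform on $[0,1]$. Put $F_i^\xi=F_i(z_i,\omega(n,\xi))$ for $i\in S$, and $F_i^\xi=F_i$ otherwise. These functions are $\{0,1\}$-valued and $\cF_i^{\cS'}$-measurable. By (a) and (b), the inductive hypothesis and Jensen's inequality,
\[ \int\prod_iF_i(x_i)\df\lambda=\int_0^1\!\!\int\prod_iF_i^\xi(x_i)\df\lambda\df\xi\ge\bar c_{k-1}^{(R(\cS'))}\Big(\int_0^1\!\!\int\prod_iF_i^\xi\df\mu\df\xi\Big). \]
We have $\cW_1(X)=\cN_S(X)$, so the last double integral is the quantity $J_1$ of Section~\ref{resampling}, with $F=\prod_{i\notin S}F_i$. Theorem~\ref{resample} and the inequality $\bar c_{|S|}\ge\bar c_{k-1}$ complete the induction.
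\end{proof}

Now take $\cS$ to consist of all non-empty sets. Then $\cF_i^{\cS}$ is the whole $\sigma$-algebra, and $R(\cS)\le(k+1)2^k=R$. Taking every $F_i$ to be the indicator of $A$, we obtain
\[ \lambda(A^{k+1})\ge\bar c_{k-1}^{(R)}(\mu(A)). \]
If the set in Theorem~\ref{ergodic} were not syndetic, its complement would contain a translate of every finite set, and hence a F{\o}lner sequence. Using this sequence in Lemma~\ref{joining} gives a contradiction. Theorem~\ref{ergodic} is proved.

\subsection{Finite groups}

We deduce the lower bound in Theorem~\ref{main}, in the stronger form that a positive proportion of all $d$ are popular. Put $\beta=\bar c_{k-1}^{(R)}(\alpha)$ and fix $\e>0$. Suppose that $|G_n|\to\infty$, that $A_n\subset G_n^k$ has density at least $\alpha$, and that $|S_d|\le(\beta-\e)|G_n|^k$ for all but $o(|G_n|)$ values of $d$.

Let $\Gamma$ be the direct sum of countably many copies of $\Z$ for the family of all groups, or of $\Q$ for the groups of prime order. Choose $g_1,g_2,\ldots\in G_n$ independently and uniformly, and put $\pi(\gamma)=\sum\gamma_ig_i$. In the second case this makes sense for each fixed $\gamma$ once $n$ is large; until then put $\pi(\gamma)=0$. Apply $\pi$ coordinatewise to $\Gamma^k$. Let $\mu_n$ be the law of $(1_{A_n}(x+\pi(\gamma)))_{\gamma\in\Gamma^k}$, where the $g_i$ are fixed and $x\in G_n^k$ is uniform. This is a random measure on the compact space $\{0,1\}^{\Gamma^k}$. Along a subsequence, it converges in distribution to a random measure $\mu$.

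Almost surely, $\mu$ is shift-invariant, and the set $A$ of points with a $1$ at the origin has $\mu(A)\ge\alpha$. If $d\in\Gamma$ has a coordinate equal to $1$, then $\pi(d)$ is uniform for large $n$. So, almost surely,
\[ \mu(A\cap T_1^{-d}A\cap\dots\cap T_k^{-d}A)\le\beta-\e \]
for all such $d$. These $d$ include a translate of every finite set, and so they meet every syndetic set.

To contradict Theorem~\ref{ergodic}, it remains to check that $\mu$ is almost surely ergodic. Let $f$ be a real function of finitely many coordinates, with $|f|\le1$. Choose $\gamma^1,\dots,\gamma^l\in\Gamma^k$ whose $kl$ entries are distinct basis vectors not involved in $f$. Given the $g_i$ that are involved in $f$, the points $x+\pi(\gamma^s)$ are independent and uniform. Hence, for large $n$, the variance of $\frac1l\sum_sf\circ T^{\gamma^s}$ under $\mu_n$ has expectation at most $1/l$. The same then holds for $\mu$. This variance bounds that of the conditional expectation of $f$ on the invariant sets. Letting $l\to\infty$ shows that this conditional expectation is almost surely constant. This completes the proof of Theorem~\ref{main}.

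\section{Bounds}\label{bounds}

In this section the family is the cyclic groups of prime order. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{JLLOS}}]
There is a constant $c>0$ such that, for every finite abelian group $G$, a subset of $G\times G$ containing no corner with $d\ne0$ has density at most $\exp(-c(\log|G|)^{1/600})$.
\end{theorem}

\subsection{Three-dimensional corners}

Let $n=\lceil\exp(C_1\log^{600}(2/\alpha))\rceil$, where $C_1$ is a large constant. Embedding $[n]$ in $\Z/4n\Z$, we see that each subset of $[n]^2$ of density at least $\alpha/2$ contains a corner with $d\neq0$.

We apply the averaging argument of Varnavides \cite{Var}. Let $p>n$ be prime, and let $A\subset(\Z/p\Z)^2$ have density at least $\alpha$. For uniformly random $x$ and $t$, the set $\{y\in[n]^2:x+ty\in A\}$ has density at least $\alpha/2$ with probability at least $\alpha/2$. There are at most $2n^3$ corners in $[n]^2$, and each is mapped to a uniformly random corner. So $c_2(\alpha)\ge\alpha/(4n^3)$. By (\ref{envelope}),
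\[ \log\frac{2}{\bar c_2(\alpha)}\le C_2\log^{600}\frac2\alpha. \]
Iterating this $32$ times and using Theorem~\ref{main}, we find an absolute constant $C$ with
\begin{equation}\label{qp}
M_3(\alpha)\ge\bar c_2^{(32)}(\alpha)\ge\exp\big(-C\log^C(2/\alpha)\big).
\end{equation}

\subsection{Four-point patterns}

\begin{proof}[Proof of Theorem~\ref{four}]
We may take $P=\{0,v_1,v_2,v_3\}$. Let $q$ be the greatest common divisor of all the coordinates of the $v_i$. Passing to the densest residue class of $A$ modulo $q$ and rescaling changes densities by factors depending only on $P$. So we may assume that $q=1$.

Choose a prime $p\in[BN,2BN]$, where $B$ is large in terms of $P$. The map $(\Z/p\Z)^3\to(\Z/p\Z)^r$ given by $y\mapsto\sum y_iv_i$ is surjective. Apply (\ref{qp}) to the preimage of $A$, which has density at least $\alpha'=\alpha/(2B)^r$. We obtain a residue $d\ne0$ and $(M_3(\alpha')-o(1))p^r$ points $x$ with $x+dP\subset A$ modulo $p$.

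Every coordinate of every $dv_i$ is then congruent to an integer of absolute value less than $N$. Since $q=1$, the residue $d$ has a representative $d_0$ with $|d_0|=O_P(N)$. If $B$ is large enough, each congruence $x+d_0v_i\equiv x'$ with $x,x'\in[N]^r$ is an equality. So all the configurations we found are translates of $d_0P$ inside $A$.
\end{proof}

\subsection{Three commuting transformations}

\begin{theorem}
There is an absolute constant $C$ with the following property. If $T_1,T_2,T_3$ are commuting, invertible, jointly ergodic transformations of a standard probability space, and $\mu(A)=\alpha>0$, then
\[ \mu(A\cap T_1^{-n}A\cap T_2^{-n}A\cap T_3^{-n}A)\ge\exp\big(-C\log^C(2/\alpha)\big) \]
for a set of integers $n$ with bounded gaps.
\end{theorem}
\begin{proof}
The suspension on $X\times[0,1)^3$ is an ergodic action of $\mathbb{R}^3$. By continuity, its restriction to $\Q^3$ is ergodic too. Apply Theorem~\ref{ergodic} with $\Gamma=\Q$ to the set $A\times[0,1/2)^3$. For this set, the four-fold intersection at time $d$ has measure at most that for $A$ at time $n$, where $n$ is the integer nearest to $d$. A syndetic subset of $\Q$ has bounded gaps, so (\ref{qp}) gives the result.
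\end{proof}

By \cite{DS}, no fixed power of $\alpha$ can replace this bound.

\subsection{Conclusion}

Combining Theorem~\ref{four} with the constructions in \cite{FSSSZ,SSZ}, we have
\[ \exp\big(-C_P\log^C(2/\alpha)\big)\le\pdd_P(\alpha)\le\exp\big(-c_P\log^2(1/\alpha)\big) \]
for $0<\alpha<1/2$. This holds for every four-point set spanning three dimensions, and for every four-point set which spans the plane and is not in strictly convex position. In higher dimensions, Theorem~\ref{main} shows that, for groups of prime order, $M_k$ is quasipolynomial if and only if $c_{k-1}$ is.

Some questions remain. Our exponent $C$ is very large, and we do not know whether the iteration in Theorem~\ref{main} can be replaced by a fixed power of $c_{k-1}$. The proof gives no bound on how large $G$ must be. Finally, for four points in strictly convex position we prove only the quasipolynomial lower bound, whereas the upper bound in \cite{SSZ} is $\alpha^{5-o(1)}$.

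\end{document}
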